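# Montgomery's conjecture on mixed character sums for almost all characters of prime modulus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that almost all Dirichlet characters $\chi$ of prime modulus $p$ satisfy
$$\max_\theta\Big|\sum_{n<p}\chi(n)e(n\theta)\Big|\sim\frac2\pi\sqrt p\,\log\log p .$$
This is a sharp form, for almost all characters, of the estimate that Montgomery conjectured for the Legendre symbol. The previous upper bound was $O(\sqrt p\log p)$. We also prove that almost all characters have cancellation in every interval of length $H$ once $H/\log p\to\infty$, and that this range is optimal.

## 1. Introduction

Write $e(t)=e^{2\pi it}$. For a nonprincipal character $\chi$ modulo a prime $p$, put
$$M(\chi)=\frac1{\sqrt p}\max_\theta\Big|\sum_{n=0}^{p-1}\chi(n)e(n\theta)\Big|,\qquad M^*(\chi)=\frac1{\sqrt p}\max_{\theta,I}\Big|\sum_{n\in I}\chi(n)e(n\theta)\Big|,$$
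where $I$ runs over intervals of at most $p$ integers.

### Previous results

For the Legendre symbol, $\sqrt p\,M(\chi)$ is the maximum of the Fekete polynomial on the unit circle. In this case Montgomery [Mo] proved
$$\log\log p\ll M(\chi)\ll\log p,$$
and conjectured that the lower bound is the true order.

Conrey, Granville, Poonen and Soundararajan [CGPS] showed that large values are doubly exponentially rare. Iggidr [Ig] proved this in a wide uniform range and for characters of other orders. He observed that his estimates point to the stronger bound $M(\chi)\le\frac2\pi\log\log p+O(1)$. Tardy [Ta] extended both of Montgomery's bounds to all characters and to incomplete sums.

At the single point $\theta=0$, Montgomery and Vaughan [MV] obtained the bound $\sqrt p\log\log p$ for incomplete sums under the Generalized Riemann Hypothesis (GRH). For the maximum over $\theta$, I know of no earlier proof that $M(\chi)=o(\log p)$ for any infinite family of characters of prime modulus, even under GRH.

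The obstacle is cancellation in short intervals with arbitrary starting point. Burgess's bound [Bu] requires length about $p^{1/4}$. The much shorter ranges known under GRH [GS] concern initial intervals.

### New results

Let $\mathcal F(x)$ be the set of nonprincipal characters modulo primes $p\in(x,2x]$. Throughout, $x$ and $p$ are large, and $C$ and all implied constants are absolute.

**Theorem 1.** All but a proportion $O((\log x)^{-1/2})$ of the characters $\chi\in\mathcal F(x)$ satisfy
$$M(\chi)=\frac2\pi\log\log p+O(\log\log\log p).$$

**Theorem 2.** All but a proportion $O((\log x)^{-1/2})$ of the characters $\chi\in\mathcal F(x)$ satisfy
$$\Big|\sum_{K<n\le K+H}\chi(n)\Big|\ll\frac{H}{\log(2+H/\log p)}\tag{1}$$
simultaneously for all integers $K$ and $1\le H\le p$. Conversely, for every $\chi$ of order greater than $2$ and every $1\le H\le p^{1/4}$, some $K$ makes the left side $\gg\min(H,\log p)$.

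**Theorem 3.** For $V\ge C\log\log x$, the proportion of $\chi\in\mathcal F(x)$ with $M^*(\chi)>V$ is $O(e^{-V/32})$.

These three theorems use one recent result, the quasi-Riemann hypothesis for Dedekind zeta functions.

**Theorem Z** (Cureton–Thorner [CT, Theorem 1.1]; also Liu [Li, Main theorem], with a larger half-plane). *For every number field $\mathbb K$, the function $\zeta_{\mathbb K}(s)$ has no zero with $\Re s>31/32$.*

Both sources are preprints of October 2026, and the first is accompanied by a Lean formalization. Theorem Z enters only through Lemma 5. It is also an immediate consequence of GRH for Dedekind zeta functions.

The last theorem does not use Theorem Z. Its first case is elementary and applies to every prime.

**Theorem 4.** Let $\mathcal G$ be one of the following families:

(a) the nonprincipal characters modulo a single prime $p=x$;

(b) the Legendre symbols modulo the primes in $(x,2x]$.

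In case (b), assume that the Hasse–Weil $L$-functions of elliptic and hyperelliptic curves over $\mathbb Q$ are entire of order one and satisfy the conjectured functional equation and the Riemann hypothesis.

Then for $V\ge C\sqrt{\log x}$, the proportion of $\chi\in\mathcal G$ with $M^*(\chi)>V$ is $O(e^{-V/32})$.

Montgomery's conjecture for the Legendre symbol itself remains open. For that character we obtain only the conditional Theorem 4(b).

### The method

Averaging moments of short sums over both $\chi$ and the starting point leads to counting the roots modulo $p$ of polynomials $\prod(Z+j_i)-\prod(Z+j_i')$. These congruences also appear, with bounded degree, in [BKS]. As in Breuillard and Varjú [BV], the prime ideal theorem converts the average number of roots into a number of irreducible factors.

We cannot evaluate that number accurately enough. The new idea is to use only the fact that it is *independent of the size of the primes*. With a decreasing sequence of test polynomials, we transfer upper bounds from primes near $y$ to primes near $y^2$. We start where the primes are comparable to the interval length, so that the problem is easy.

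This gives Theorems 2 and 3. To reach the constant $2/\pi$, we show that many well-separated lengths can be tested for essentially the cost of one.

## 2. Moments at different scales

A *test polynomial of width $B$* is a linear combination $F$ of monomials
$$X_{j_1}\cdots X_{j_k}\overline X_{j'_1}\cdots\overline X_{j'_k},\qquad k\ge0,\quad |j_i|,|j_i'|\le B.\tag{2}$$
Its degree is the largest $k$ that occurs.

For any polynomial, $\|\cdot\|$ denotes the sum of the absolute values of its coefficients. This norm is submultiplicative, so $\|\Phi(t)\|\le\|\Phi\|$ whenever $\|t\|\le1$. Inequalities between test polynomials are understood on the polydisc $|X_j|\le1$.

Write $F[\chi,K]$ for the value of $F$ at $X_j=\chi(K+j)$. Write $\mathbb EF$ for its mean when the $X_j$ are independent and uniform on the unit circle. Expanding the power gives
$$\mathbb E\Big|\sum a_jX_j\Big|^{2k}\le k!\Big(\sum|a_j|^2\Big)^k.\tag{3}$$

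Attach to the monomial (2) the polynomials $P(Z)=\prod(Z+j_i)$ and $Q(Z)=\prod(Z+j'_i)$. Let $p>2B$ be prime, and put
$$\mathcal A_p(F)=\frac1{p-1}\sum_{\chi\bmod p}\ \sum_{K\bmod p}F[\chi,K],$$
where the principal character is included. By orthogonality, $\mathcal A_p$ sends the monomial (2) to
$$\nu_p(P,Q)=\#\{K\in\mathbb F_p:P(K)=Q(K)\ne0\}.$$

If $P=Q$, the monomial has mean $1$, and $\nu_p=p-s(P)$, where $s(P)\le k$ is the number of distinct roots of $P$. If $P\ne Q$, it has mean $0$, and $\nu_p\le k$ because $P\not\equiv Q\pmod p$. Hence
$$|\mathcal A_p(F)-p\,\mathbb EF|\le\|F\|\deg F.\tag{4}$$

Fix a smooth function $w\ge0$ that is supported in $[1/2,3]$, is positive on $[1,2]$, and has integral $1$. Put
$$\langle f\rangle_y=\frac1y\sum_pf(p)\,w(p/y)\log p,\qquad \mu_y(F)=\langle\mathcal A_p(F)\rangle_y.$$
Then $\langle1\rangle_y\ll1$ and $\langle p\rangle_y\ll y$. The functional $\mu_y$ is positive. Since $|\mathcal F(x)|\asymp x^2/\log x$,
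$$\frac1{|\mathcal F(x)|}\sum_{\chi\in\mathcal F(x)}\sum_{K\bmod p}F[\chi,K]\ll\mu_x(F)\qquad(F\ge0).\tag{5}$$

**Lemma 5.** Let $\mathbb K$ be a number field of degree $n$ and discriminant $d_{\mathbb K}$. Let $\rho_{\mathbb K}(p)$ be the number of its prime ideals of norm $p$. For $y\ge2$,
$$\langle\rho_{\mathbb K}\rangle_y=1+O\big(y^{-1/64}(n+\log|d_{\mathbb K}|)\big).$$

*Proof.* Let $s=\sigma+i\tau$ with $1/2\le\sigma\le2$, and put $\mathcal L=\log|d_{\mathbb K}|+n\log(|\tau|+2)$. By [LO, Lemmas 5.4 and 5.6],
$$\frac{\zeta_{\mathbb K}'}{\zeta_{\mathbb K}}(s)+\frac1{s-1}=\sum_{|\Im\varrho-\tau|\le1}\frac1{s-\varrho}+O(\mathcal L),$$
where the sum is over nontrivial zeros and has $O(\mathcal L)$ terms. By Theorem Z, the right side is $O(\mathcal L)$ for $\sigma\ge63/64$.

Mellin inversion and a shift to the line $\sigma=63/64$ give
$$\sum_{\mathfrak a}\Lambda(\mathfrak a)w(N\mathfrak a/y)=y+O\big(y^{63/64}(n+\log|d_{\mathbb K}|)\big).$$
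Ideals whose norm is not prime contribute $O(n\sqrt y)$. ∎

**Proposition 6.** There is a linear functional $\mathcal R$ on test polynomials, independent of $y$, with the following properties. It satisfies $|\mathcal R(F)|\le\|F\|\deg F$. If $F$ has width $B\ge1$, $y\ge5B$ and $\deg F\le\log y$, then
$$\mu_y(F)=\langle p\rangle_y\,\mathbb EF+\mathcal R(F)+O(\|F\|y^{-1/100}).\tag{6}$$

*Proof.* It suffices to treat a monomial (2). If $P=Q$, define $\mathcal R=-s(P)$ and apply Lemma 5 to $\mathbb Q$.

Otherwise, factor $P-Q=f_0\,g_1^{e_1}\cdots g_r^{e_r}$ in $\mathbb Z[Z]$. Here $f_0$ is an integer times a product of linear factors of $P$, and the $g_i$ are nonconstant, irreducible, pairwise coprime and coprime to $P$. Define $\mathcal R=r$, so that $0\le r\le k$.

Put $g=g_1\cdots g_r$. Let $\Delta\neq0$ be the product of the leading coefficient of $P-Q$, the discriminant of $g$, and the resultant of $g$ and $P$. The last two factors are omitted if $r=0$. Let $\mathbb K_i$ be the field generated by a root of $g_i$.

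If $p\nmid\Delta$, the residues counted by $\nu_p$ are exactly the roots of $g$, and these roots are simple. The Dedekind–Kummer theorem then gives
$$\nu_p(P,Q)=\sum_{i\le r}\rho_{\mathbb K_i}(p).\tag{7}$$

Put $\ell=\log y$. Every divisor of $P-Q$ in $\mathbb Z[Z]$ has norm at most $2^k\|P-Q\|\le e^{O(\ell^2)}$, by the usual Mahler measure inequalities. Hadamard's inequality gives $\log|\Delta|\ll\ell^3$. Rescaling $g_i$ to a monic integral polynomial gives $\log|d_{\mathbb K_i}|\ll\ell^4$.

Both sides of (7) are at most $k$ for every $p>2B$. The primes dividing $\Delta$ therefore change the average by $O(\ell^4/y)$. Lemma 5 now yields $\langle\nu_p\rangle_y=r+O(\ell^5y^{-1/64})$, which proves (6). ∎

The definition of $\mathcal R$ is symmetric in $P$ and $Q$. Thus $\mathcal R(F)$ is real whenever $F$ is real-valued.

## 3. Threshold polynomials

We combine the Fejér kernel with the standard majority-vote amplification. Part (e) is a variant of the Newman–Rivlin approximation of monomials [NR]. "Dyadic" means belonging to $\{1,2,4,\dots\}$.

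**Lemma 7.** Let $D\ge4$ be an integer. There are real polynomials $\Psi_n=\Psi_{n,D}$, indexed by dyadic $n$, with the following properties for $t\in[0,1]$.

(a) $0\le\Psi_{2n}(t)\le\Psi_n(t)\le1$.

(b) $\Psi_n(t)\le(2D^2t)^n$.

(c) $\Psi_n(t)\ge2/3$ if $t\ge16/D^2$.

(d) $\deg\Psi_n\le4nD$ and $\|\Psi_n\|\le e^{8nD}$.

(e) For each real $d\ge1$ there is a real polynomial $\Psi^\flat$ such that
$$\deg\Psi^\flat\le dD,\qquad\|\Psi^\flat\|\le e^{3dD},\qquad|\Psi_n(t)-\Psi^\flat(t)|\le8ne^{-d^2/(8n)}.$$

(f) For each integer $b\ge n$ there is a real polynomial $\Psi^\sharp$ such that
$$\deg\Psi^\sharp<b,\qquad\|\Psi^\sharp\|\le D^{13b},\qquad|\Psi_n(t)-\Psi^\sharp(t)|\le D^{13b}t^b.$$

*Proof.* Let $T_j$ denote the Chebyshev polynomials, and put
$$v(t)=D^{-2}\sum_{a,a'=1}^DT_{|a-a'|}(1-2t),\qquad u=1-v.$$
For $t=\sin^2\phi$,
$$v=D^{-2}\sum_{a,a'}\cos\big(2(a-a')\phi\big)=\Big(\frac{\sin D\phi}{D\sin\phi}\Big)^2.$$
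On $[0,1]$ we therefore have $0\le v\le\min(1,1/(D^2t))$ and
$$u\le2tD^{-2}\sum_{a,a'}(a-a')^2\le D^2t/3.$$
The Chebyshev recurrence gives $\|T_j(1-2t)\|\le7^j$, so $\|u\|+\|v\|\le7^D$.

Define
$$\beta_n(z)=\sum_{j=n}^{2n}\binom{2n}jz^j(1-z)^{2n-j},\qquad\Theta_n=\beta_1\beta_2\beta_4\cdots\beta_n,\qquad\Psi_n=\Theta_n(u).$$
For $z\in[0,1]$, $\beta_n(z)$ is the probability of at least $n$ successes in $2n$ trials. Hence
$$0\le\beta_n\le1,\qquad \beta_n(z)\le(4z)^n,\qquad 1-\beta_n(z)\le(4(1-z))^n.$$
This proves (a) and (b). It also proves (c), since there $v\le1/16$ and $\sum_{j\ge1}4^{-j}=1/3$. Part (d) follows from $1+2+4+\dots+n<2n$ and $\|\beta_n(u)\|\le(\|u\|+\|v\|)^{2n}$.

For complex $z$ we have
$$|\Theta_n(z)|\le(|z|+|1-z|)^{4n}.\tag{8}$$

To prove (e), write $\Theta_n\big(\frac{1+\cos\phi}2\big)=\sum_{0\le j<4n}\theta_j\cos j\phi$. On the lines $\Im\phi=\pm\gamma$, (8) bounds this by $(\cosh\gamma)^{4n}\le e^{2n\gamma^2}$. Shifting the integral for $\theta_j$ with $\gamma=j/(4n)$ gives $|\theta_j|\le2e^{-j^2/(8n)}$.

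Take $\Psi^\flat=\sum_{j\le d}\theta_jT_j(u-v)$. The degree and error bounds follow at once. The recurrence gives $\|T_j(u-v)\|\le(3\cdot7^D)^j$, so $\|\Psi^\flat\|\le4(3\cdot7^D)^d\le e^{3dD}$.

To prove (f), let $t$ be complex with $|t|\le D^{-2}$. Then $t=\sin^2\phi$ for some $|\phi|\le\pi/(2D)$, so $|v|\le\cosh\pi<12$. By (8), $|\Psi_n(t)|\le W:=25^{4n}$. The coefficient of $t^j$ in $\Psi_n$ is thus at most $WD^{2j}$ in absolute value.

Let $\Psi^\sharp$ consist of the terms of degree less than $b$. Then $\|\Psi^\sharp\|\le WD^{2b}$. For $0\le t\le1/(2D^2)$, the omitted terms total at most $2W(D^2t)^b$. For larger $t\le1$,
$$|\Psi_n-\Psi^\sharp|\le1+W\sum_{j<b}2^{-j}(2D^2t)^j\le3W(2D^2t)^b.$$
Since $n\le b$ and $6\cdot25^4\le D^{11}$, part (f) follows. ∎

From now on, $A=10^4$.

## 4. One length

For $c=(c_1,\dots,c_B)$ with all $|c_j|\le1$, put
$$\lambda_c=\frac1B\sum_{j=1}^Bc_jX_j,\qquad N_c(\chi,\eta)=\#\{K\bmod p:|\lambda_c[\chi,K]|\ge\eta\}.$$

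**Proposition 8.** Let $D\ge4$ and $B$ be integers with $e^{4AD}\log x\le B\le x/5$. Uniformly in $c$, the average of $N_c(\chi,4/D)$ over $\mathcal F(x)$ is $O(B^{1/4})$.

*Proof.* For dyadic $n$, put $F_n=\Psi_{n,D}(|\lambda_c|^2)$ and $y_n=e^{ADn}$. Thus $y_{2n}=y_n^2$. By Lemma 7(d),
$$\deg F_n\le(4/A)\log y_n,\qquad\|F_n\|\le y_n^{8/A}.$$

Let $n_0\le n_1$ be the least dyadic integers with $y_{n_0}\ge5B$ and $y_{n_1}\ge x$. Since $y_1<5B$, we have $y_{n_0}<25B^2$ and $y_{n_1}<x^2$. In particular $n_1\le\log x$. For $n\le n_1$, Lemma 7(b) and (3) give
$$\mathbb EF_n\le(2D^2n/B)^n\le(2D^2e^{-4AD})^n\le y_n^{-2}.\tag{9}$$

At the first scale, the trivial bound gives
$$\mathcal R(F_{n_0})\le\|F_{n_0}\|\deg F_{n_0}\ll B^{1/4}.$$

For $n_0\le n<n_1$, apply (6) at $y=y_n$ to $F_n-F_{2n}$. This polynomial lies between $0$ and $F_n$, has degree at most $\log y_n$, and has norm at most $2y_n^{16/A}$. Using (9),
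$$0\le\mu_{y_n}(F_n-F_{2n})=\mathcal R(F_n)-\mathcal R(F_{2n})+O(y_n^{-1/200}).$$
Summing over $n$ gives $\mathcal R(F_{n_1})\le\mathcal R(F_{n_0})+O(1)$.

Finally, apply (6) at $y=x$ to $F_{n_1}$, whose norm is at most $x^{16/A}$. With (9), this gives
$$\mu_x(F_{n_1})=\mathcal R(F_{n_1})+O(1)\ll B^{1/4}.$$
Lemma 7(c) and (5) complete the proof. ∎

*Proof of (1).* Take all $c_j=1$. Let $B$ be dyadic with $e^{16A}\log x\le B\le x/5$, and put $D=\lfloor\log(B/\log x)/(4A)\rfloor$.

Replacing $K$ by $K+1$ changes $\lambda_c$ by at most $2/B$. So if $|\lambda_c[\chi,K]|\ge8/D$ for a single $K$, then $N_c(\chi,4/D)\ge2B/D$. By Proposition 8, this happens for a proportion $\ll DB^{-3/4}\ll B^{-1/2}$ of the characters. The sum of these proportions over $B$ is $O((\log x)^{-1/2})$.

For the remaining characters, every sum of dyadic length $B\le x/5$ is $O(\omega(B))$, where
$$\omega(B)=\frac{B}{\log(2+B/\log x)}.$$
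For $B<e^{16A}\log x$ this bound is trivial. An interval of length $H\le2x$ splits into $O(1)$ intervals of each dyadic length $B\le\min(H,x/5)$. Since $\omega(B)\ll\omega(H)\sqrt{B/H}$ for $B\le H$, we obtain (1). ∎

## 5. Many lengths at once

Put $L=\log\log x$ and $u_s=L^{20}(3/2)^s$. Let $S$ be the set of integers $s\ge0$ with $e^{u_{s+1}}\le\sqrt x$, so that $|S|\le3L$. For $s\in S$, put
$$h_s=\sum_{e^{u_s}<|j|\le e^{u_{s+1}}}\frac{X_j}j.$$
The estimate (1) gives $h_s[\chi,K]\ll1$, hence a total of $O(L)$. To find the leading constant in Theorem 1, we need the total to be $o(L)$.

**Proposition 9.** All but a proportion $O(1/\log x)$ of the $\chi\in\mathcal F(x)$ satisfy
$$\sum_{s\in S}\min(|h_s[\chi,K]|,1)\ll\log L\qquad\text{for every }K.$$

*Proof.* **Step 1: patterns.** A *pattern* consists of indices $s_1<\dots<s_{m+1}$ in $S$ and integer powers of two $\varepsilon_1,\dots,\varepsilon_m\in[1/(2L),1]$. Writing $U_i=u_{s_i}$, we require
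$$U_{i+1}\ge L^{20}U_i\quad(i\le m),\qquad\sum_{i\le m}\varepsilon_i\ge144A.$$
A pair $(\chi,K)$ *exhibits* the pattern if $|h_{s_i}[\chi,K]|\ge\varepsilon_i$ for all $i\le m$, and $|h_{s_{m+1}}[\chi,K]|\ge1/L$.

Suppose that the sum in the proposition exceeds a sufficiently large multiple of $\log L$. Discard the terms smaller than $1/L$, which total at most $3$. Split the remaining indices into residue classes modulo $\lceil20\log L/\log(3/2)\rceil$. Some class contributes at least $288A+1$. Take its largest index as $s_{m+1}$, and round its other terms down to powers of two. This produces a pattern that $(\chi,K)$ exhibits.

There are at most $(C\log L)^{3L}\le e^{L^2}$ patterns. It therefore suffices to show that a fixed pattern is exhibited, for some $K$, by only a proportion $O(e^{-L^3})$ of the characters.

**Step 2: the test.** Fix a pattern, and put $t_i=|h_{s_i}/(2U_i)|^2$ for $i\le m+1$. These polynomials involve disjoint sets of variables and satisfy $\|t_i\|\le1$. By (3),
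$$\mathbb Et_i^k\le(ke^{-U_i})^k.\tag{10}$$

Write $t_*=t_{m+1}$, $H_*=e^{U_{m+1}}$ and $y_0=5H_*^{3/2}$. Note that $y_0\le x$. All test polynomials below have width $y_0/5$.

Let $y_0\le y\le x$. For $i\le m$, put
$$D_i=\lceil8U_i/\varepsilon_i\rceil,\qquad b_i=\lceil8\log y/U_i\rceil,$$
and let $n_i$ be the largest dyadic integer not exceeding $\log y/(AD_i)$. It exists because $\log y/U_i\ge L^{20}$. We have
$$D_i\le\frac{9U_i}{\varepsilon_i}\le e^{2L},\qquad\frac{\varepsilon_i\log y}{18AU_i}\le n_i\le b_i\le\frac{9\log y}{U_i}\le e^L.\tag{11}$$

Define
$$g_i=\Psi_{n_i,D_i}(t_i),\qquad G_y=\prod_{i\le m}g_i.$$
By Lemma 7(a), $G_y$ is nonincreasing in $y$. By Lemma 7(b), (10), (11) and $U_i\ge L^{20}$,
$$\mathbb EG_y\le\exp\Big(-\frac12\sum_{i\le m} n_iU_i\Big)\le y^{-4},\qquad\mathbb Et_i^{b_i}\le y^{-4}.\tag{12}$$

**Step 3: reducing the norm.** Lemma 7(d) gives only $\|G_y\|\le y^{8m/A}$, which is too large for (6). We construct a real-valued test polynomial $F_y$ with
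$$\deg F_y\le\tfrac12\log y,\qquad\|F_y\|\le y^{1/200},\qquad|G_y-F_y|\le e^{-L^4}\sum_{j\le m}t_j^{b_j}.\tag{13}$$

Put $\kappa_i=L^{-15}\log y/U_i$, so that $\kappa_i\ge L^5$. Let $g_i^\flat$ be the approximation to $g_i$ given by Lemma 7(e) with $d=n_i/L\ge1$. By (11), $n_i/(8L^2)\ge4\kappa_i$ and $8n_i\le e^{\kappa_i}$. Hence
$$|g_i-g_i^\flat|\le e^{-3\kappa_i},\qquad\|g_i^\flat\|\le y^{3/(AL)},\qquad\deg g_i^\flat\le\frac{\log y}{AL}.$$

Let $g_i^\sharp$ be the approximation given by Lemma 7(f) with $b=b_i$. By (11) and the separation of the $U_j$,
$$\prod_{i<j\le m}D_j^{13b_j}\le\exp\Big(\frac{468L\log y}{U_{i+1}}\Big)\le e^{\kappa_i}\le y^{1/A}.\tag{14}$$

Consider the telescoping identity
$$G_y=\prod_{j\le m}g_j^\flat+\sum_{i\le m}\Big(\prod_{j<i}g_j^\flat\Big)(g_i-g_i^\flat)\prod_{i<j\le m}g_j.$$
Define $F_y$ by replacing each $g_j$ in the last product with $g_j^\sharp$. Each summand now contains at most one factor of full degree.

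Since $m\le3L$, we obtain
$$\|F_y\|\le(2m+1)\,y^{9/A}\,y^{8/A}\,y^{1/A}\le y^{1/200},$$
$$\deg F_y\le(7/A)\log y+\sum_{j\le m}b_j\le\tfrac12\log y.$$
By Lemma 7(f) and (14),
$$\Big|\prod_{i<j\le m}g_j-\prod_{i<j\le m}g_j^\sharp\Big|\le e^{\kappa_i}\sum_{j\le m}t_j^{b_j}.$$
Also $\prod_{j<i}|g_j^\flat|\le2$. Thus
$$|G_y-F_y|\le2\sum_{i\le m}e^{-2\kappa_i}\sum_{j\le m}t_j^{b_j},$$
which completes the proof of (13).

**Step 4: transfer.** Let $y\le y'\le\min(y^2,x)$. By (4) and (12), $\mu_{y'}(t_j^{b_j})\ll\log x$. By (12) and (13), $\mathbb E|F_y|\ll y^{-4}$. Since $y\ge e^{L^{20}}$, (6) and (13) give
$$\mu_{y'}(t_*G_y)=\mathcal R(t_*F_y)+O(e^{-L^4/2}).\tag{15}$$
The same formula holds with the factor $t_*$ omitted.

The main term of (15) does not depend on $y'$. As $G_{y'}\le G_y$, it follows that
$$\mu_{y'}(t_*G_{y'})\le\mu_y(t_*G_y)+O(e^{-L^4/2}).$$
We pass from $y_0$ to $x$ in $O(L)$ such steps, and obtain
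$$\mu_x(t_*G_x)\le\mu_{y_0}(t_*G_{y_0})+O(Le^{-L^4/2}).\tag{16}$$

**Step 5: the first scale.** Let $y_0/2\le p\le3y_0$. For nonprincipal $\chi$, the Pólya–Vinogradov inequality and partial summation give
$$h_{s_{m+1}}[\chi,K]\ll\frac{\sqrt p\log p}{H_*}.$$
For the principal character, the sum is at most $1/H_*$ in absolute value, because its coefficients add to zero and at most one character value vanishes. In both cases $t_*[\chi,K]\ll H_*^{-1/2}$.

Formula (15) without $t_*$, together with the trivial bound for $\mathcal R$, gives $\mu_{y_0}(G_{y_0})\ll y_0^{1/200}\log y_0$. Hence
$$\mu_{y_0}(t_*G_{y_0})\ll H_*^{-1/4}\le e^{-L^4}.$$
So (16) yields $\mu_x(t_*G_x)\ll Le^{-L^4/2}$.

If $(\chi,K)$ exhibits the pattern, then $t_i[\chi,K]\ge16/D_i^2$ for every $i\le m$. By Lemma 7(c),
$$(t_*G_x)[\chi,K]\ge(2L\log x)^{-2}(2/3)^m\ge e^{-O(L)}.$$
Now (5) gives the bound required in Step 1. ∎

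## 6. Proof of Theorem 1

Write $\theta=(\xi-K)/p$ with $K\in\mathbb Z$ and $|\xi|\le1/2$. Expanding $\chi$ by Gauss sums gives, for any interval $I$,
$$\frac1{\sqrt p}\Big|\sum_{n\in I}\chi(n)e(n\theta)\Big|=\Big|\sum_{|j|<p/2}\overline\chi(K+j)\,\frac1p\sum_{n\in I}e\Big(\frac{n(j+\xi)}p\Big)\Big|.\tag{17}$$

Take $I=\{0,\dots,p-1\}$. The term $j=0$ is at most $1$. For $j\ne0$, the coefficient of $\overline\chi(K+j)$ is
$$\frac{e(\xi)-1}{2\pi ij}+O(j^{-2}+p^{-1}).$$
Since the maximum of $|e(\xi)-1|$ is $2$,
$$M(\chi)=\frac1\pi\max_K|h(\chi,K)|+O(1),\qquad h(\chi,K)=\sum_{0<|j|<p/2}\frac{\chi(K+j)}j.\tag{18}$$

### Upper bound

Suppose that $\chi$ satisfies (1) and the conclusion of Proposition 9. By partial summation, any subinterval of $\pm[Y,2Y]$ contributes $O(1/\log(2+Y/\log x))$ to $h(\chi,K)$. We split the sum into four ranges.

- The terms with $|j|\le\log x$ contribute at most $2L+O(1)$, trivially.
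- The terms with $\log x<|j|\le e^{L^{20}}$ contribute $\ll\sum_{k\le2L^{20}}1/k\ll\log L$.
- Each $h_s$ consists of $O(u_s)$ dyadic blocks, each contributing $O(1/u_s)$. So $h_s\ll1$, and Proposition 9 gives $\sum_{s\in S}|h_s|\ll\log L$.
- The remaining terms have $|j|>x^{1/3}$ and contribute $O(1)$.

By (18), $M(\chi)\le\frac2\pi L+O(\log L)$.

### Lower bound

We use Montgomery's weighted averaging [Mo], with Fejér kernels as weights.

**Lemma 10.** For $j\bmod p$, let $a_j$ be real numbers and let $R_j\ge1$ be integers with $\prod_jR_j\le p^{1/10}$. If the order of $\chi$ exceeds every $R_j$, then
$$\max_K\Big|\sum_ja_j\chi(K+j)\Big|\ge\sum_j\Big(1-\frac1{R_j}\Big)|a_j|-O\Big(p^{-1/3}\sum_j|a_j|\Big).$$

*Proof.* The Fejér kernel
$$\Phi_R(z)=1+\sum_{1\le r<R}(1-r/R)(z^r+\overline z^{\,r})$$
is nonnegative for $|z|\in\{0,1\}$, and its coefficients sum to $R$. Choose signs $\sigma_j$ with $\sigma_ja_j=|a_j|$, and put
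$$W(K)=\prod_j\Phi_{R_j}(\sigma_j\chi(K+j))\ge0.$$
At most $\log p$ of these factors are nonconstant.

We use Weil's bound [IK, Theorem 11.23] in the following form. If $j_1,\dots,j_k$ are distinct modulo $p$ and some $\chi^{r_i}$ is nonprincipal, then $\sum_K\prod_i\chi^{r_i}(K+j_i)\ll k\sqrt p$. Expanding $W$ therefore gives
$$\frac1p\sum_KW(K)=1+O(p^{-1/3}),$$
$$\frac1p\sum_KW(K)\chi(K+j)=\sigma_j\Big(1-\frac1{R_j}\Big)+O(p^{-1/3}).$$
Multiply the second formula by $a_j$, sum over $j$, and compare with the first. ∎

Take $a_0=0$ and $a_j=1/j$ for $0<|j|<p/2$. Put $J=\lfloor(\log p)/40\rfloor$. Let $R_j=\lceil J/|j|\rceil$ for $0<|j|\le J$, and $R_j=1$ otherwise. Then $\prod R_j\le(2e)^{2J}\le p^{1/10}$, and
$$\sum_j(1-1/R_j)|a_j|=2\log J+O(1).$$
By (18), $M(\chi)\ge\frac2\pi\log\log p-O(1)$ whenever $\chi$ has order greater than $\log p$. This excludes at most $(\log p)^2$ characters modulo $p$, and Theorem 1 follows. ∎

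For the converse in Theorem 2, take $a_j=1$ for $1\le j\le H$ and $a_j=0$ otherwise. Take $R_j=2$ for $1\le j\le\min(H,(\log p)/10)$ and $R_j=1$ otherwise. Lemma 10 gives the claim. ∎

## 7. Proofs of Theorems 3 and 4

Let $S_\chi(H)$ be the maximum of $|\sum_{n\in I}\chi(n)e(n\alpha)|$ over all real $\alpha$ and all intervals $I$ of at most $H$ integers.

For $j\ne0$, the coefficient of $\overline\chi(K+j)$ in (17) is a difference of two exponentials with phases linear in $j$, divided by $2ip\sin(\pi(j+\xi)/p)$. For each sign of $j$, the modulus of this denominator increases with $|j|$ and is at least $2|j|$. Partial summation on dyadic blocks gives
$$M^*(\chi)\le1+2\sum_{H<p/2,\ H\text{ dyadic}}\frac{S_\chi(H)}H.\tag{19}$$

**Lemma 11.** Let $\mathcal G$ be a family of nonprincipal characters with prime moduli in $[x,2x]$, and let $H_1\ge3$. Suppose that for each dyadic $H\in[H_1,x]$ there is $\eta(H)>0$ with the following property: for $B=\lfloor H^{1/4}\rfloor$, the average of $N_c(\chi,\eta(H))$ over $\mathcal G$ is $O(H^{1/16})$, uniformly in $c$.

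Then for $V\ge C\big(\log H_1+\sum_H\eta(H)\big)$, the proportion of $\chi\in\mathcal G$ with $M^*(\chi)>V$ is $O(e^{-V/32})$.

*Proof.* Fix $H$. Let $Z(\chi)$ be the sum of $N_c(\chi,\eta(H))$ over the $B^2$ vectors $c_j=e(aj/B^2)$, $0\le a<B^2$. Its average is $O(H^{9/16})$. So $Z(\chi)\le H^{3/4}$ outside a proportion $O(H^{-3/16})$ of the characters.

Shifting an interval by at most $B$ changes a twisted sum by at most $2B$. Averaging over these shifts gives
$$\Big|\sum_{n\in I}\chi(n)e(n\alpha)\Big|\le\sum_{K\in I}\Big|\frac1B\sum_{j=1}^B\chi(K+j)e(j\alpha)\Big|+2B.$$
Rounding $\alpha$ to the nearest multiple of $B^{-2}$ changes each summand by at most $\pi/B$. Thus
$$S_\chi(H)\le H\eta(H)+Z(\chi)+O(H^{3/4}).$$

Use this in (19) for $H\ge e^{V/4}$. The excluded proportion is $O(e^{-3V/64})$. For smaller $H$, use $S_\chi(H)\le H$. We obtain
$$M^*(\chi)\le\frac V{2\log2}+2\sum_H\eta(H)+O(1)\le V.\qquad∎$$

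*Proof of Theorem 3.* Take $H_1=(\log x)^{16}$. For $H_1\le H\le x$, put $D=\lfloor\log H/(32A)\rfloor$ and $\eta(H)=4/D$. Then
$$e^{4AD}\log x\le H^{3/16}\le B.$$
So Proposition 8 supplies the hypothesis of Lemma 11. Finally, the sum of $\eta(H)\ll1/\log H$ over dyadic $H\le x$ is $O(\log\log x)$. ∎

*Proof of Theorem 4.* We claim that for $B\le x^{1/4}$ and $1\le k\le\log x$,
$$\frac1{|\mathcal G|}\sum_{\chi\in\mathcal G}\sum_{K\bmod p}|\lambda_c[\chi,K]|^{2k}\ll x(2k/B)^k+(\log x)^6.\tag{20}$$
In case (a), this follows from (3) and (4).

In case (b), expand the power into sums $\sum_K\big(\frac{f(K)}p\big)$, where $f=\prod_{i\le2k}(Z+j_i)$. At most $(2kB)^k$ tuples make $f$ a square, and these give the first term of (20).

For the other tuples, let $f_0$ be the product of the linear factors that occur in $f$ to odd multiplicity. Then
$$\sum_K\Big(\frac{f(K)}p\Big)=-a_p+O(k),$$
where $a_p$ is the trace of Frobenius on the curve $Y^2=f_0(Z)$. In genus zero, $a_p=0$.

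The genus is less than $k$. Every bad prime divides $2$ or a nonzero difference $j_i-j_{i'}$, and every conductor exponent is $O(k^2)$ by [BK]. So the logarithm of the conductor is $O((\log x)^5)$. Under the stated hypothesis, the prime number theorem [IK, Theorem 5.15] gives
$$\sum_{p\le z}\frac{a_p\log p}{\sqrt p}\ll\sqrt x(\log x)^6\qquad(z\le2x).$$
By partial summation, the average of $a_p$ over the primes in $(x,2x]$ is $O((\log x)^6)$. This proves (20).

Now take $H_1=e^{\sqrt{\log x}}$. For $H_1\le H\le x$, put
$$k=\Big\lceil\frac{10\log x}{\log H}\Big\rceil,\qquad\eta(H)=\exp\Big(-\frac{(\log H)^2}{440\log x}\Big).$$
With $B=\lfloor H^{1/4}\rfloor$, we have $(2k/B)^k\le H^{-k/5}\le x^{-2}$ and $\eta(H)^{-2k}\le H^{1/20}$. By (20), the average of $N_c(\chi,\eta(H))$ is
$$\ll H^{1/20}(\log x)^6\ll H^{1/16}.$$
The sum of $\eta(H)$ over dyadic $H$ is $O(\sqrt{\log x})$, so Lemma 11 completes the proof. ∎
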